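\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\vp}{\varpi}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Gal}{\operatorname{Gal}}
\begin{document}
\title[A Weyl law for the discrete series]
{A Weyl law for the discrete series of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the asymptotic number of supercuspidal representations of bounded depth of a reductive $p$-adic group, with an explicit main term and a best possible remainder. There is no condition on the residual characteristic or on the ramification of the group. We show that almost all of these representations are compactly induced. For quasi-split groups we prove an asymptotic form of the numerical local Langlands correspondence.
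\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In this paper we count the supercuspidal representations of a reductive $p$-adic group. Let $F$ be a finite extension of $\mathbb Q_p$ with residue field of order $q$, and let $G$ be a connected reductive group over $F$, of absolute rank $\ell\geq1$ and with compact centre. We prove that, as the integer $n$ tends to infinity, the number of irreducible supercuspidal representations of $G$ of depth at most $n$ is
\begin{equation}\label{eq:intro}
v\,q^{\ell n}+O(q^{(\ell-1)n}),\qquad
v=\sum_T\frac{\vol(T)\vol(\omega_T)}{|W_T|}>0.
\end{equation}
Here $T$ runs over the conjugacy classes of elliptic maximal tori, wildly ramified ones included, $W_T=N_G(T)/T$, and $\omega_T$ is an explicit compact open subset of the dual of the Lie algebra of $T$. The same formula counts the discrete series. It is a special case of Theorem \ref{thm:weyl}, in which the bound on the depth is replaced by an arbitrary compact open ``window'' in the dual of the Lie algebra of $G$. For a group with noncompact centre, the result applies to the quotient by the maximal split central torus.

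For $\mathrm{GL}_N$ the discrete series have been counted exactly \cite{BH}. The comparison with the number of Galois representations is Henniart's numerical local Langlands correspondence \cite{Hen}. If $G$ splits over a tame extension and $p$ does not divide the order of the Weyl group, then Yu's construction gives all supercuspidal representations \cite{Yu,Kim,Fin}, and these can in principle be enumerated. For general groups and small $p$, say for $E_8(\mathbb Q_2)$, we know of no such list, and as far as we know even the order of magnitude in (\ref{eq:intro}) was open. The closest work in this generality is that of Lapid and Shusterman \cite{LaSh}, who study the share of the supercuspidal, discrete and elliptic representations in the Plancherel mass at a given congruence level. In that problem a discrete series representation is weighted by its formal degree and its number of fixed vectors. These weights vary by powers of $q^n$, so the weighted count does not control the number of representations.

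We obtain two further results. A folklore conjecture asserts that every supercuspidal representation of $G$ is induced from a compact open subgroup. It is known, among other cases, for general linear groups \cite{BK}, for classical groups with $p\neq2$ \cite{Ste}, and in the tame case above. We do not settle this conjecture, but we show for every $G$ that it holds with at most $O(q^{(\ell-1/2)n})$ exceptions among the representations counted in (\ref{eq:intro}) (Theorem \ref{thm:cind}). Secondly, for quasi-split $G$ we count the enhanced discrete Langlands parameters of depth at most $n$. Their number agrees, up to $O(q^{(\ell-1)n})$, with the number of discrete series in a canonical window (Theorem \ref{thm:llc}).

The proof of (\ref{eq:intro}) does not construct any representations. We compute the dimension of the space spanned by the characters of bounded depth on the elliptic tori. Away from the singular elements this is a space of band-limited functions, which accounts for the main term. Near the singular elements we show that the characters span a space of bounded dimension on every ball of radius $q^{-n}$, \emph{uniformly in $n$ and in the ball}. This is a quantitative form of the method of Howe and Harish-Chandra \cite{How1,HC}. Earlier quantitative results on characters near semisimple elements are due to Adler and Korman \cite{AK} and to Meyer and Solleveld \cite{MS}. We allow a bounded loss in every radius, and this lets us dispense with tameness. Finally, the representations which are not supercuspidal are discarded by means of the poles of Harish-Chandra's $\mu$-function.

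\section{Reductive $p$-adic groups}
\subsection{Notation and conventions}
\subsubsection{The field and the group}
Let $\mc O$ be the ring of integers of $F$ and $\vp$ a uniformizer. We normalize the valuation and absolute value of $\overline F$ by $\val(\vp)=1$ and $|\vp|=q^{-1}$. Let $\psi$ be a character of $F$ which is trivial on $\mc O$ but not on $\vp^{-1}\mc O$. We use the same letter for an algebraic group and its group of $F$-points. The group $G$ is as in the introduction, and $\g$ is its Lie algebra. An invariant nondegenerate symmetric form identifies $\g^*$ with $\g$, so that we can speak of nilpotent, semisimple and regular elements of $\g^*$. ``Regular'' always means regular semisimple.

Representations are smooth and complex, and are counted up to isomorphism. The character $\Theta_\pi$ of an irreducible representation $\pi$ is locally integrable on $G$ and locally constant on the regular set \cite{HC}. We set it equal to zero elsewhere.

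The letter $C$ and all implied constants depend only on $G$, on the auxiliary choices made in this section, and on the window $\Omega$ defined below. The integer $n$ is always assumed to be sufficiently large.

\subsubsection{Congruence subgroups}
Fix an embedding $G\subset\mathrm{GL}_N(F)$ in which some maximal split torus is diagonal. Put $L=\g\cap M_N(\mc O)$ and $K_k=G\cap(1+\vp^kM_N(\mc O))$. The \emph{level} of $\pi$ is the least $k\geq1$ with $\pi^{K_k}\neq0$. For a lattice $\Lambda$ we write $\Lambda^\perp=\{\xi\mid\langle\xi,\Lambda\rangle\subset\mc O\}$. We give $\g$ and $\g^*$ the norms with unit balls $L$ and $L^\perp$.

There is a constant $c_0$ such that, for $k\geq c_0$, the map $\exp:\vp^kL\to K_k$ is a bijection which respects Haar measures, and
\[
\psi_\xi(e^X)=\psi(\langle\xi,X\rangle)
\]
is a character of $K_k$ whenever $\|\xi\|\leq q^{2k-c_0}$. If this character occurs in $\pi|_{K_k}$ we say that \emph{$\pi$ contains $(k,\xi)$}. The following observation is due to Howe \cite{How2}.

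\begin{lem}\label{lem:int}
If an irreducible representation contains $(k,\xi)$ and $(j,\eta)$, then $\xi+\vp^{-k}L^\perp$ meets $g(\eta+\vp^{-j}L^\perp)$ for some $g\in G$.
\end{lem}
\begin{proof}
By irreducibility some $g\in G$ intertwines the two characters. Then $\xi-g\eta$ lies in $(\vp^kL\cap g\vp^jL)^\perp=\vp^{-k}L^\perp+g\vp^{-j}L^\perp$.
\end{proof}

\subsection{Windows}
\begin{defn}
A window is a compact open subset $\Omega\subset\g^*$. Choose $j$ such that $\Omega+\vp^jL^\perp=\Omega$. We denote by $\Irr(\Omega,n)$ the set of irreducible representations of $G$ which contain $(n-j,\xi)$ for some $\xi\in\vp^{-n}\Omega$.
\end{defn}
This is the $p$-adic form of the semiclassical localization used in \cite{NV}. For fixed $i$ and large $n$ the group $K_{n-i}/K_{n+i}$ is abelian, and its characters are of the form $\psi_\xi$. Hence for large $n$ the definition does not depend on $j$. By a finite covering argument it then depends only on the set $G\Omega$. The members of $\Irr(\Omega,n)$ have level at most $n+C$.

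If $\Omega=\Lambda^\perp$ for a lattice $\Lambda\subset\g$, then $\Irr(\Omega,n)$ consists of the irreducible representations with a nonzero vector fixed by $\exp(\vp^n\Lambda)$. The window which describes depth is given in paragraph \ref{sub:depth}.

\subsection{Elliptic tori}
\subsubsection{The volume of a window}
Let $\mc T$ be a set of representatives for the conjugacy classes of elliptic maximal tori of $G$. It is finite and nonempty, and each $T\in\mc T$ is compact. Let $\Sigma_T$ be the set of roots of $T$ over $\overline F$, and let $W_T=N_G(T)/T$. We view $\ft^*$ as the subspace of $\g^*$ which annihilates the root spaces. Choose Haar measures on $T$ and $\ft$ which correspond under $\exp$ near $0$, and give $\ft^*$ the dual measure, so that $\vol(\Lambda)\vol(\Lambda^\perp)=1$. We define
\begin{equation}\label{eq:v}
\omega_T=\ft^*\cap G\Omega,\qquad
v(\Omega)=\sum_{T\in\mc T}\frac{\vol(T)\vol(\omega_T)}{|W_T|}.
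\end{equation}
The number $v(\Omega)$ is independent of the choice of measures. It is positive if $0\in\Omega$.

\begin{lem}\label{lem:clos}
The set $\ft^*\cap\overline{G\Omega}$ is compact, and has the same measure as the open set $\omega_T$.
\end{lem}
\begin{proof}
Invariant polynomials are bounded on $\overline{G\Omega}$, which gives compactness. Let a regular element $\xi\in\ft^*$ be a limit of elements $\xi_i\in G\Omega$. After a small conjugation we may assume that $\xi_i\in\ft^*$. Choose $g_i$ with $g_i\xi_i\in\Omega$. The action map from $G/T\times\ft^*_{\rm reg}$ to the regular set is proper and $T$ is compact. So a subsequence of $(g_i)$ converges, and $\xi\in G\Omega$. Thus the two sets have the same regular elements.
\end{proof}

\subsubsection{Centralizers}
Let $z\in T\in\mc T$ and let $H$ be its connected centralizer. Only finitely many groups $H$ arise in this way. We have $\g=\h\oplus\mf r$, where $\mf r\otimes\overline F$ is the sum of the root spaces with $\alpha(z)\neq1$. We view $\h^*$ as the annihilator of $\mf r$. Put
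\[
s(z)=\max\{\val(\alpha(z)-1)\mid\alpha\in\Sigma_T,\ \alpha(z)\neq1\},
\]
with $s(z)=0$ if this set is empty.

For each $H$ we fix a lattice $\h_0\subset\h$. If $H=T$ we take any $W_T$-stable lattice $\ft_0$, and we write $T_m=\exp(\vp^m\ft_0)$ for large $m$. Otherwise we take the Lie algebra of the Bruhat--Tits group scheme of a special vertex in the apartment of a maximal split torus $A$ of $H$. Then $\h_0$ is the sum of its intersections with the weight spaces of $A$. It is preserved by the stabilizer $K_H$ of the vertex, and $H=K_HP_0$ for a minimal parabolic subgroup $P_0\supset A$ (see \cite[Section 3]{Tits}).

\subsubsection{The distance to the singular set}
The homomorphisms $\alpha\in\Sigma_T$ and $t\mapsto w(t)t^{-1}$, for $1\neq w\in W_T$, have nonzero $F$-linear differentials. Therefore
\begin{equation}\label{eq:vol}
\vol\{t\mid\val(\alpha(t)-1)\geq r\}=O(q^{-r}),\qquad
\vol\{t\mid w(t)\in tT_r\}=O(q^{-r}).
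\end{equation}
Indeed, both sets are subgroups of $T$, so it is enough to check this near the identity.

\begin{lem}\label{lem:cover}
For every integer $b\geq0$ there is a constant $C_b$ with the following property. For all large $n$ and all $t\in T$ there exist $z\in T$, with connected centralizer $H$, and an integer $m$ such that
\[
n\leq m\leq n+C_b,\qquad m\geq s(z)+b,\qquad t\in z\exp(\ft\cap\vp^m\h_0).
\]
\end{lem}
\begin{proof}
Let $\Psi\subset\Sigma_T$, let $r$ be large, and suppose that $\val(\alpha(t)-1)\geq r$ for all $\alpha\in\Psi$. The homomorphism $(\alpha)_{\alpha\in\Psi}$ maps a fixed small open subgroup of the compact group $T$ onto an open subgroup of its image. So there is a small $X\in\ft$ with $\alpha(e^X)=\alpha(t)$ for $\alpha\in\Psi$. Since $|d\alpha(X)|\leq q^{-r}$ for these $\alpha$, we can arrange that $\|X\|\leq Cq^{-r}$ by changing $X$ within the common kernel of the $d\alpha$. Put $z=te^{-X}$. Then $\alpha(z)=1$ for $\alpha\in\Psi$. Moreover, for a suitable constant $c_1$, we have $X\in\vp^{r-c_1}\h_0$ for each of our groups $H\supset T$, and $\val(\alpha(e^X)-1)\geq r-c_1$ for every root $\alpha$.

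Now put $d=b+c_1+1$. By the pigeonhole principle there is an integer $r$, with $0\leq r-n-c_1\leq d|\Sigma_T|$, such that none of the numbers $\val(\alpha(t)-1)$ lies in the open interval $(r-d,r)$. Apply the above to the set $\Psi$ of roots for which this number is at least $r$. For $\alpha\notin\Psi$ we get $\val(\alpha(z)-1)=\val(\alpha(t)-1)\leq r-d$. Hence $m=r-c_1$ has the required properties.
\end{proof}

\section{Fourier coefficients of characters}
In this section we relate the oscillation of $\Theta_\pi$ near a point of an elliptic torus to the characters $\psi_\xi$ contained in $\pi$. For $z\in T\in\mc T$ with connected centralizer $H$, and for $\xi\in\h^*$, we put
\[
a_\pi(z,m,\xi)=\int_{\vp^m\h_0}\Theta_\pi(ze^X)\,\psi(-\langle\xi,X\rangle)\,dX.
\]

\subsection{Descent to the centralizer}
\begin{prop}\label{prop:desc}
There is a positive integer $c$ with the following property. Let $\pi$ be irreducible and let $m\geq s(z)+c$. Then the integral $a_\pi(z,m,\xi)$ converges absolutely. If it is nonzero, and if
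\[
k\geq m+c,\qquad\|\xi\|\leq q^{k+m-s(z)-c},
\]
then $\pi$ contains $(k,\xi)$.
\end{prop}
\begin{proof}
Write $s=s(z)$. In this proof we use the equivalent norm on $\g$ with unit ball $\h_0\oplus(\mf r\cap L)$. Let $B$ be the ball of radius $q^{-m}$, and let $\mathrm{pr}:\g\to\h$ be the projection along $\mf r$. The operator $\Ad(z^{-1})-1$ is diagonal in a fixed basis of root vectors, so its inverse $R$ on $\mf r$ has norm at most $Cq^s$. For $Z+X\in B$, with $Z\in\mf r$ and $X\in\h$, put $Y=RZ$. Then $\|Y\|\leq Cq^{s-m}$ and
\[
e^Yze^Xe^{-Y}=z\exp\Phi(Z+X),\qquad
\Phi(Z+X):=\log(e^{Y+Z}e^Xe^{-Y}).
\]
Consider $\log(e^{Y+Z}e^Xe^{-Y})-Z-X$ as a power series in three independent variables. All its monomials have degree at least $2$, and each of them involves $Z$ or $X$. On our domain it therefore has Lipschitz constant at most $Cq^{-m}$ in $Y$, and at most $Cq^{s-m}$ in $Z$ and $X$. It follows that $\Phi-\mathrm{id}$ has Lipschitz constant at most $Cq^{s-m}$, which is less than $1$ if $c$ is large. So $\Phi$ is an isometry of $B$ onto itself. The map $P=\mathrm{pr}\circ\Phi^{-1}:B\to\vp^m\h_0$ has the following properties:
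\begin{enumerate}
\item[(i)] $ze^U$ is conjugate to $ze^{P(U)}$ for all $U\in B$.
\item[(ii)] $P-\mathrm{pr}$ vanishes on $\vp^m\h_0$ and has Lipschitz constant at most $Cq^{s-m}$.
\end{enumerate}

Let $k\geq m+c$. For $V\in\vp^kL\subset B$ and $X\in\vp^m\h_0$ put $\kappa_V(X)=P(\log(e^Xe^V))$. The function $\log(e^Xe^V)-X-V$ has norm at most $Cq^{-m-k}$, and Lipschitz constant at most $Cq^{-k}$ in $X$. By (ii), $\kappa_V$ is an isometry of $\vp^m\h_0$, hence a measure preserving bijection, and
\[
\|\kappa_V(X)-X-\mathrm{pr}(V)\|\leq Cq^{s-m-k}.
\]
If $c$ is large, the bound on $\|\xi\|$ gives $\langle\xi,\kappa_V(X)-X-V\rangle\in\mc O$. Using (i) we find that, for every $V\in\vp^kL$,
\begin{equation}\label{eq:shift}
a_\pi(z,m,\xi)=\int_{\vp^m\h_0}\Theta_\pi(ze^Xe^V)\,\psi(-\langle\xi,X+V\rangle)\,dX.
\end{equation}
The integrand is absolutely integrable in $(X,V)$, because $\Theta_\pi$ is locally integrable. The same substitution, applied to $|\Theta_\pi|$, therefore proves the convergence. Now average (\ref{eq:shift}) over $V$. For fixed $X$, the average of $\Theta_\pi(ze^Xe^V)\psi(-\langle\xi,V\rangle)$ is the trace of $\pi(ze^X)$ composed with the projection onto the $\psi_\xi$-eigenspace of $K_k$. This is zero unless $\pi$ contains $(k,\xi)$.
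\end{proof}
We enlarge $c$ so that also $\val(\alpha(t)-1)\geq m-c$ for all $m\geq c$, all $t\in T_m$ and all roots $\alpha$.

\subsection{Frequencies near the nilpotent cone}
The next result is the core of Howe's finiteness theorem \cite{How1,HC}. We include a proof of the form that we need. Here $\h^*$ carries the norm with unit ball $\h_0^\perp$.

\begin{prop}\label{prop:howe}
There exist a constant $R_H$ and an open $F^\times$-stable subset $\mc C_H\subset\h^*$, containing all nonzero nilpotent elements and empty if $H=T$, with the following property. Let $\theta$ be an $H$-invariant function on $\Ad(H)\h_0$ which is integrable on $\h_0$, and let
\[
\hat\theta(\xi)=\int_{\h_0}\theta(X)\psi(-\langle\xi,X\rangle)\,dX.
\]
If $\xi\in\mc C_H$ and $\|\xi\|\geq R_H$, then $\hat\theta(\xi)$ is a linear combination, with coefficients independent of $\theta$, of values $\hat\theta(\eta)$ with $\|\eta\|<\|\xi\|$.
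\end{prop}
\begin{proof}
By compactness it suffices to treat a conical neighbourhood of one nonzero nilpotent element $\nu$. The Jacobson--Morozov theorem gives a cocharacter $\lambda$ of $H$ whose gradings $\h=\bigoplus\h(i)$ and $\h^*=\bigoplus\h^*(i)$ satisfy
\[
\nu\in\h^*({\geq}1)\subset\ad^*(\h)\nu.
\]
This condition involves only the filtration defined by $\lambda$. Since $H=K_HP_0$, the same filtration is defined by a $K_H$-conjugate of a dominant cocharacter of $A$. So we may assume that $\h_0$ is graded.

Put $\gamma=\lambda(\vp)$ and $\h_1=\Ad(\gamma)\h_0$. For $\xi$ in a small conical neighbourhood of $\nu$ we have $\|\gamma\xi\|\leq q^{-1}\|\xi\|$. By invariance,
\[
\hat\theta(\xi)=\int_{\h_1}\theta(X)\psi(-\langle\gamma\xi,X\rangle)\,dX.
\]
We claim that the compact open set $\h_1\setminus\h_0$ contributes nothing when $\|\xi\|=q^r$ is large. An element $X$ of this set does not lie in $\h({\geq}0)$, which is the annihilator of $\h^*({\geq}1)$. So the linear form $Y\mapsto\langle\gamma\nu,[Y,X]\rangle$ is nonzero. After shrinking the neighbourhood, the form $Y\mapsto\langle\gamma\xi,[Y,X]\rangle$ has norm at least $q^r/C$, uniformly in $X$. Substitute $\Ad(e^Y)X$ for $X$, and average over $Y\in\vp^{\lceil2r/3\rceil}\h_0$. For large $r$ the substitution preserves $\h_1\setminus\h_0$, the terms of order at least two in $Y$ do not affect the phase, and the linear term gives a nontrivial character of $Y$. This proves the claim.

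The remaining integral over $\h_0\cap\h_1$ is the average of $\hat\theta(\gamma\xi+\zeta)$ over $\zeta$ in the bounded set $(\h_0\cap\h_1)^\perp$. For large $r$ we have $\|\gamma\xi+\zeta\|<\|\xi\|$.
\end{proof}

\subsection{A uniform finiteness theorem}
From now on we fix a window $\Omega$.

\begin{lem}\label{lem:high}
Every sufficiently large integer $b>c$ has the following property. If $\pi\in\Irr(\Omega,n)$ and $m\geq s(z)+b$, then $a_\pi(z,m,\xi)=0$ for all $\xi\in\h^*\setminus\mc C_H$ with $\|\xi\|\geq q^{\max(m,n)+b}$.
\end{lem}
\begin{proof}
Suppose that $a_\pi(z,m,\xi)\neq0$, and write $\|\xi\|=q^r$. Proposition \ref{prop:desc} applies with $k=r-b+c$. By Lemma \ref{lem:int}, the unit vector $\vp^r\xi$ lies within distance $q^{c-b}$ of $\vp^{r-n}G\Omega$. Let $f_1,\dots,f_\ell$ be homogeneous generators of the invariant polynomials on $\g^*$. Since $r-n\geq b$, we get $|f_i(\vp^r\xi)|\leq Cq^{c-b}$ for all $i$. But the unit vectors of $\h^*\setminus\mc C_H$ form a compact set without nilpotent elements, so $\max_i|f_i|$ has a positive lower bound on it. For large $b$ this is a contradiction.
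\end{proof}
We fix such a $b$, so large that each $\omega_T$ lies in the ball of radius $q^b$.

\begin{thm}\label{thm:fin}
Let $a$ be an integer. The restrictions of the characters $\Theta_\pi$, $\pi\in\Irr(\Omega,n)$, to a coset of $T_{n-a}$ in $T$ span a space whose dimension is bounded independently of $n$ and of the coset.
\end{thm}
\begin{proof}
By Lemma \ref{lem:cover}, the coset is covered by a bounded number of sets $z\exp(\vp^m\h_0)$ with $m\geq n$ and $m\geq s(z)+b$. Fix one of them, and let $\theta$ be a linear combination of the functions $X\mapsto\Theta_\pi(z\exp(\vp^mX))$. By Lemma \ref{lem:high}, $\hat\theta$ vanishes outside the union of $\mc C_H$ and a fixed ball. By Proposition \ref{prop:howe} and induction on $\|\xi\|$, it is determined by its values on a fixed larger ball, hence on a fixed finite subset of $\h^*/\h_0^\perp$. These values determine $\theta$ almost everywhere, and by local constancy they determine it at every point where $z\exp(\vp^mX)$ is regular.
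\end{proof}

\section{The space of elliptic characters}
Let $\mc E_n$ be the span of the restrictions of the characters $\Theta_\pi$, $\pi\in\Irr(\Omega,n)$, to the set of regular elliptic elements of $G$. In this section we compute its dimension.

\begin{thm}\label{thm:ell}
We have $\dim\mc E_n=v(\Omega)q^{\ell n}+o(q^{\ell n})$. If $G\Omega$ is closed, the remainder is $O(q^{(\ell-1)n})$.
\end{thm}
\begin{proof}
For each $T\in\mc T$ choose $W_T$-stable compact open subsets $\omega_T^\pm$ of $\ft^*$ such that $\omega_T^-\subset\omega_T$ and $\omega_T^+\supset\ft^*\cap\overline{G\Omega}$. Define $v^\pm$ by using these sets in (\ref{eq:v}). We will show that
\begin{equation}\label{eq:sand}
v^-q^{\ell n}-O(q^{(\ell-1)n})\leq\dim\mc E_n\leq v^+q^{\ell n}+O(q^{(\ell-1)n}),
\end{equation}
with constants depending on the $\omega_T^\pm$. This suffices. By Lemma \ref{lem:clos} we can make $v^\pm$ as close to $v(\Omega)$ as we like, and if $G\Omega$ is closed we can take $\omega_T^\pm=\omega_T$.

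Let $m=n-a$, where $a$ is a large constant. Let $T'$ be the set of regular $z\in T$ such that $s(z)\leq2m-n-b$ and $w(z)\notin zT_m$ for all $1\neq w\in W_T$. It is a union of cosets of $T_m$, which $W_T$ permutes freely. By (\ref{eq:vol}) its complement has volume $O(q^{-n})$, so it consists of $O(q^{(\ell-1)n})$ cosets.

Let $z\in T'$, let $\pi$ be irreducible, and suppose that $a_\pi(z,m,\xi)\neq0$. We claim that if $a$ is large enough then
\begin{equation}\label{eq:dich}
\vp^n\xi\in\omega_T^-\ \Longrightarrow\ \pi\in\Irr(\Omega,n)\ \Longrightarrow\ \vp^n\xi\in\omega_T^+.
\end{equation}
In both implications we have $\|\xi\|\leq q^{n+b}\leq q^{2m-s(z)}$: in the first by the choice of $b$, and in the second by Lemma \ref{lem:high}. So $\pi$ contains $(m+c,\xi)$ by Proposition \ref{prop:desc}.

For the first implication, cover the compact set $\omega_T^-$ by finitely many sets $g^{-1}\Omega$. For large $a$ we have $gK_{m+c}g^{-1}\supset K_{n-j}$ for each of these $g$. Hence $\pi$ contains $(n-j,g\xi)$ for some $g$ with $g\xi\in\vp^{-n}\Omega$. For the second implication, Lemma \ref{lem:int} shows that $\vp^n\xi$ lies within distance $q^{c-a}$ of $G\Omega$. But the compact set $\{\eta\in\ft^*\setminus\omega_T^+\mid\|\eta\|\leq q^b\}$ has positive distance to $G\Omega$. This proves (\ref{eq:dich}).

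We may assume that the $\omega_T^\pm$ are stable under translation by $\vp^a\ft_0^\perp$. Let $\mc A^\pm$ be the space of families $(\phi_T)_{T\in\mc T}$, where $\phi_T$ is a $W_T$-invariant function on $T'$ which, on each coset $zT_m$, is a linear combination of the functions $ze^X\mapsto\psi(\langle\xi,X\rangle)$ with $\xi\in\vp^{-n}\omega_T^\pm$. Counting cosets and frequencies gives
\[
\dim\mc A^\pm=\sum_T\frac{\vol(T')\vol(\vp^{-n}\omega_T^\pm)}{|W_T|}
=v^\pm q^{\ell n}+O(q^{(\ell-1)n}).
\]
By (\ref{eq:dich}), restriction to the sets $T'$ maps $\mc E_n$ into $\mc A^+$. By Theorem \ref{thm:fin}, the restriction of $\mc E_n$ to the sets $T\setminus T'$ has dimension $O(q^{(\ell-1)n})$. This gives the upper bound in (\ref{eq:sand}).

For the lower bound, let $\phi\in\mc A^-$ be such that
\begin{equation}\label{eq:orth}
\sum_T|W_T|^{-1}\int_{T'}\overline{\phi_T(t)}\,\Theta_\pi(t)\,dt=0
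\end{equation}
for all $\pi\in\Irr(\Omega,n)$. By (\ref{eq:dich}), equation (\ref{eq:orth}) then holds for every irreducible $\pi$. The $\phi_T$ are locally constant, $W_T$-invariant, and compactly supported in the regular set. So there is an $f\in C_c^\infty(G)$ whose orbital integrals equal $\overline{\phi_T}/|D|$ on $T'$ and vanish on all other regular classes, where $D$ is the Weyl discriminant. By the Weyl integration formula, $\operatorname{tr}\pi(f)=0$ for all irreducible $\pi$. Kazhdan's density theorem \cite[Theorem 0]{Kaz} says that all regular orbital integrals of such a function vanish. Thus $\phi=0$, and $\dim\mc A^-\leq\dim\mc E_n$.
\end{proof}

The characters of the discrete series are orthonormal on the elliptic set (see \cite[Section 6]{Art}), and hence linearly independent there. This yields a first bound.

\begin{cor}\label{cor:levi}
Let $M$ be a Levi subgroup of $G$, let $A_M$ be its maximal split central torus, and let $\nu$ be a character of $A_M$. The number of essentially square integrable irreducible representations of $M$ of level at most $n$, on which $A_M$ acts by $\nu$, is $O(q^{(\ell-\dim A_M)n})$.
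\end{cor}
\begin{proof}
Let $M^\flat$ be the algebraic subgroup generated by the derived group and the maximal anisotropic central torus of $M$. It has compact centre and rank $\ell-\dim A_M$. By Theorem \ref{thm:ell} it has $O(q^{(\ell-\dim A_M)n})$ discrete series representations of level at most $n$. Each representation in the statement contains one of these. On $F$-points the normal subgroup $M^\flat A_M$ has finite index in $M$, so we conclude by Frobenius reciprocity.
\end{proof}

\section{The Weyl law}
In this section we show that the supercuspidal representations account for nearly all of $\mc E_n$.

\subsection{Poles of the $\mu$-function}
Let $M$ be a proper Levi subgroup and put $r=\dim A_M$. The unramified characters of $M$ are the characters of a quotient $M/M^1$, which is a lattice of rank $r$. Let $\sigma$ be an irreducible supercuspidal representation of $M$. Harish-Chandra's $\mu$-function is a product of rational functions $\chi\mapsto\mu_\alpha(\sigma\otimes\chi)$ of the unramified character $\chi$, indexed by the positive reduced roots $\alpha$ of $A_M$. We use two known facts.
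\begin{enumerate}
\item[(M1)] Suppose that $\mu_\alpha(\sigma\otimes\chi)$ is not constant. Then the inertial class of $\sigma$ is fixed by an element $s_\alpha\in N_G(M)$ which acts on $A_M$ as the reflection in $\alpha$. Moreover $\chi(h_\alpha)$ takes at most four values on the poles of $\mu_\alpha(\sigma\otimes\chi)$. Here $h_\alpha$ generates the group of those elements of $M/M^1$ which are proportional to $\alpha^\vee$ and are killed by all unramified $\chi$ with $\sigma\otimes\chi\simeq\sigma$. This is due to Harish-Chandra and Silberger \cite[Theorem 1.6]{Sil1}; see also \cite[Section 3]{Sol}.
\item[(M2)] If $(M,\sigma)$ is the cuspidal support of a discrete series representation of $G$, then there are $r$ linearly independent roots $\alpha$ such that $\mu_\alpha$ has a pole at $\sigma$ \cite{Sil2}. More precisely, $\sigma$ is a residual point in the sense of Opdam \cite{Opd}, by Heiermann's theorem \cite[Section 8]{Hei}.
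\end{enumerate}
The characters $\chi$ with $\sigma\otimes\chi\simeq\sigma$ are trivial on $A_M$. Hence $h_\alpha$ is nonzero and belongs to a finite set which does not depend on $\sigma$.

Recall that an irreducible tempered representation is \emph{elliptic} if its character does not vanish identically on the regular elliptic set.

\begin{prop}\label{prop:noncusp}
The number of elliptic tempered representations of $G$ which have level at most $n$ and are not supercuspidal is $O(q^{(\ell-1)n})$.
\end{prop}
\begin{proof}
We work with the finitely many standard Levi subgroups. By the Iwasawa decomposition and Jacquet's lemma, the levels of an irreducible representation and of its cuspidal support differ by a bounded amount. Also, a representation parabolically induced from an irreducible one has bounded length.

We first count the discrete series with cuspidal support $(M,\sigma)$, where $M\neq G$. Fix roots $\alpha_1,\dots,\alpha_r$ as in (M2). By (M1), the central character of $\sigma$ is trivial on all $s_{\alpha_i}(x)x^{-1}$ with $x$ in the maximal compact subgroup $X_*(A_M)\otimes\mc O^\times$ of $A_M$. These elements generate a subgroup of finite index in it, because $F$ has characteristic zero. So after an unramified twist of $\sigma$, its central character on $A_M$ belongs to a fixed finite set. By Corollary \ref{cor:levi} there are $O(q^{(\ell-r)n})$ possibilities for the inertial class of $\sigma$. The $h_{\alpha_i}$ span a sublattice of bounded index in $M/M^1$. By (M1), each inertial class therefore contains a bounded number of common poles of the $\mu_{\alpha_i}$. Since $r\geq1$, we obtain $O(q^{(\ell-1)n})$ representations.

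Any other elliptic tempered representation is a summand of a representation induced from a discrete series representation $\delta$ of a proper Levi subgroup $M$. By \cite[Proposition 2.1]{Art}, $\delta$ is fixed by some $w\in N_G(M)/M$ which has no nonzero fixed vector in $X_*(A_M)$. Then $w-1$ is an isogeny of $A_M$, so the central character of $\delta$ on $A_M$ again belongs to a fixed finite set. We conclude by Corollary \ref{cor:levi}.
\end{proof}

\subsection{The main theorem}
\begin{thm}\label{thm:weyl}
Let $G$ be a connected reductive group of absolute rank $\ell\geq1$ with compact centre over a finite extension of $\mathbb Q_p$, and let $\Omega$ be a window. Let $N(\Omega,n)$ be the number of supercuspidal representations in $\Irr(\Omega,n)$. Then
\[
N(\Omega,n)=v(\Omega)q^{\ell n}+o(q^{\ell n}).
\]
If $G\Omega$ is closed, then
\[
N(\Omega,n)=v(\Omega)q^{\ell n}+O(q^{(\ell-1)n}).
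\]
The same formulas hold for the number of discrete series representations, and for the number of elliptic tempered representations, in $\Irr(\Omega,n)$.
\end{thm}
\begin{proof}
By linear independence, $N(\Omega,n)\leq\dim\mc E_n$. By the Langlands classification, the character of an irreducible $\pi$ is a linear combination of properly induced characters and of irreducible tempered characters with the same cuspidal support as $\pi$. The former vanish on the regular elliptic set. So $\mc E_n$ is contained in the span of the supercuspidal characters in $\Irr(\Omega,n)$ and the non-supercuspidal elliptic tempered characters of level at most $n+C$. All assertions now follow from Theorem \ref{thm:ell} and Proposition \ref{prop:noncusp}.
\end{proof}

\section{Compact induction}
In this section we show that almost all the representations just counted are induced from one of finitely many compact open subgroups.

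For $T\in\mc T$ choose a $T$-stable lattice in $F^N$, with endomorphism ring $\mf A$. Put $L_T=\g\cap\vp^i\mf A$, with $i$ so large that $L_T\subset\vp^{c_0}L$ and $\exp(L_T)=G\cap(1+\vp^i\mf A)$. Then $J_T=T\exp(L_T)$ is a compact open subgroup of $G$, in which all the groups $\exp(\vp^kL_T)$, $k\geq0$, are normal. The next lemma goes back in essence to \cite{How2}.

\begin{lem}\label{lem:cind}
There is a constant $c_2$ with the following property. Suppose that an irreducible representation $\pi$ contains $(k,\xi)$, where $\xi\in\ft^*$ satisfies
\begin{equation}\label{eq:reg}
|\langle\xi,d\alpha^\vee\rangle|\geq q^{k+c_2}\quad(\alpha\in\Sigma_T),\qquad
\|w\xi-\xi\|\geq q^{k+c_2}\quad(1\neq w\in W_T).
\end{equation}
Then $\pi$ is compactly induced from an irreducible representation of $J_T$.
\end{lem}
\begin{proof}
Write $\g^*=\ft^*\oplus\mf r^*$ and use a norm adapted to this sum. Let $B$ be a ball of radius $Cq^k$ containing $\vp^{-k}L_T^\perp$. The map $Y\mapsto\ad^*(Y)\xi$ from $\mf r$ to $\mf r^*$ has an inverse $R$ of norm at most $Cq^{-k-c_2}$. For $\eta+\zeta\in B$, with $\eta\in\ft^*$ and $\zeta\in\mf r^*$, put $Y=R\zeta$. Then
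\[
e^Y(\xi+\eta)-\xi=\eta+\zeta+\sum_{i\geq1}\ad^*(Y)^i\Bigl(\frac{\eta}{i!}+\frac{\zeta}{(i+1)!}\Bigr).
\]
The sum has Lipschitz constant at most $Cq^{-c_2}$ in $\eta+\zeta$. So for large $c_2$ this expression defines a bijection of $B$, and $Y\in L_T$. Thus every element of $\xi+B$ is conjugate under $\exp(L_T)$ to an element of $\xi+(B\cap\ft^*)$. By (\ref{eq:reg}), the latter set consists of regular elements and is disjoint from its images under $W_T\setminus\{1\}$. Hence $g(\xi+B)$ meets $\xi+B$ only if $g\in J_T$. As in Lemma \ref{lem:int}, it follows that only elements of $J_T$ intertwine the character $\psi_\xi$ of $\exp(\vp^kL_T)$.

Let $\rho$ be an irreducible constituent of $\pi|_{J_T}$ which contains this character. The restriction of $\rho$ to $\exp(\vp^kL_T)$ is a sum of $J_T$-conjugates of $\psi_\xi$. So only elements of $J_T$ intertwine $\rho$. By Mackey's criterion the representation compactly induced from $\rho$ is irreducible, and by Frobenius reciprocity it is isomorphic to $\pi$.
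\end{proof}

\begin{thm}\label{thm:cind}
For every window $\Omega$, all but $O(q^{(\ell-1/2)n})$ of the supercuspidal representations in $\Irr(\Omega,n)$ are compactly induced from one of the groups $J_T$.
\end{thm}
\begin{proof}
Let $\mc X\subset\mc E_n$ be the span of the characters of the exceptions, so that their number is $\dim\mc X$. For an integer $0\leq s\leq n$, let $T^{(s)}$ be the set of regular $z\in T$ with $\lceil s(z)\rceil=s$, and put $m=\lceil(n+s)/2\rceil+b$. Then $m\geq s+b$ and $2m-s\geq\max(m,n)+b$. The set $T^{(s)}$ is a union of cosets of $T_m$, and it has volume $O(q^{-s})$ by (\ref{eq:vol}).

Let $\pi$ be an exception, let $z\in T^{(s)}$, and suppose that $a_\pi(z,m,\xi)\neq0$. By Lemma \ref{lem:high} we have $\|\xi\|<q^{\max(m,n)+b}\leq Cq^n$. By Proposition \ref{prop:desc}, $\pi$ contains $(m+c,\xi)$. So (\ref{eq:reg}) must fail for $k=m+c$. This confines $\xi$ to a union of cosets of $\vp^{-m}\ft_0^\perp$ of total volume $O(q^{(\ell-1)n+m})$. The restriction of $\mc X$ to $T^{(s)}$ therefore has dimension
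\[
O(q^{-s}q^{(\ell-1)n+m})=O(q^{(\ell-1/2)n}q^{-s/2}).
\]
We sum over $s$. The rest of $T$ contributes $O(q^{(\ell-1)n})$, by (\ref{eq:vol}) and Theorem \ref{thm:fin}.
\end{proof}

\section{Examples}
\subsection{Representations of bounded depth}\label{sub:depth}
An irreducible representation has depth at most $n$ if and only if it has a nonzero vector fixed by a Moy--Prasad subgroup $G_{x,n+}$ \cite{MP}. We may take $x$ in the closure of a fixed alcove, where only finitely many lattices $\g_{x,0+}$ occur. For large integers $n$ we have $G_{x,n+}=\exp(\vp^n\g_{x,0+})$. So the irreducible representations of depth at most $n$ form the set $\Irr(\Omega^{\rm dep},n)$, where
\[
\Omega^{\rm dep}=\bigcup_x\g_{x,0+}^\perp.
\]
The set $G\Omega^{\rm dep}$ is a Moy--Prasad domain in $\g^*$, and such domains are closed (see \cite[Corollary 3.4.3]{AD} and \cite{BKV}). Hence Theorem \ref{thm:weyl} gives (\ref{eq:intro}), with $v=v(\Omega^{\rm dep})$.

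\subsection{The group $\mathrm{PGL}_2$}
The elliptic tori are the groups $E^\times/F^\times$ with $E/F$ quadratic, and $|W_T|=2$. The set $\omega_T$ consists of the elements of trace zero in $\vp^{-1}\mc O_E$. If $d_E$ denotes the valuation of the discriminant of $E/F$, we find
\[
v(\Omega^{\rm dep})=\frac{q+1}{2}+\sum_{E/F\ \text{ramified}}q^{1-\lceil d_E/2\rceil}.
\]
This equals $(q+5)/2$ for odd $p$. For $F=\mathbb Q_2$ it equals $11/2$, so wild ramification changes the main term.

For odd $p$, the classification by admissible pairs gives exactly $\frac{q+5}{2}q^n-3$ supercuspidal representations of depth at most $n$. Taking a product of $\ell$ copies of $\mathrm{PGL}_2$, we see that the remainder in Theorem \ref{thm:weyl} cannot be improved in any rank.

\section{An asymptotic numerical Langlands correspondence}
In this last section $G$ is quasi-split. We count its discrete Langlands parameters and compare the result with Theorem \ref{thm:weyl}.

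\subsection{Parameters and the Galois window}
Let $S$ be a maximal torus in a Borel subgroup of $G$, with character lattice $X$, cocharacter lattice $X^\vee$ and absolute Weyl group $W$. Let $\hat S=X\otimes\mathbb C^\times\subset\hat G$ be the dual torus, $W_F$ the Weil group, and $\Gamma=\Gal(\overline F/F)$. A parameter $\varphi:W_F\times\mathrm{SL}_2(\mathbb C)\to\hat G\rtimes W_F$ is \emph{discrete} if its centralizer $S_\varphi\subset\hat G$ is finite. It has \emph{depth at most $n$} if its $\hat G$-component is trivial on the ramification groups $W_F^r$ with $r>n$. An \emph{enhancement} of $\varphi$ is an irreducible representation of $S_\varphi/Z(\hat G)^\Gamma$. The local Langlands conjecture predicts a bijection between the discrete series of $G$ and the $\hat G$-classes of enhanced discrete parameters.

This bijection does not preserve depth in general \cite{ABPS}, so we need another window. Let $\mc D$ be the set of $\xi\in\g^*$ whose semisimple part is conjugate over $\overline F$ to an element of $X\otimes\vp^{-1}\mc O_{\overline F}$. It is defined by the inequalities $|f(\vp\xi)|\leq1$, where $f$ runs over a finite set of generators of $\mathrm{Sym}_{\mathbb Z}(X^\vee)^W$. Hence it is open and closed. There are finitely many classes of Cartan subalgebras, and every orbit has a semisimple element in its closure. So the intersection $\Omega^{\rm gal}$ of $\mc D$ with a large ball is a window with $G\Omega^{\rm gal}=\mc D$. For $\mathrm{PGL}_N$ we have $\mc D=G\Omega^{\rm dep}$.

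\subsection{Comparison of the two counts}
\begin{thm}\label{thm:llc}
The number of $\hat G$-classes of enhanced discrete parameters of depth at most $n$ is $v(\Omega^{\rm gal})q^{\ell n}+O(q^{(\ell-1)n})$. In particular it differs from the number of discrete series representations in $\Irr(\Omega^{\rm gal},n)$ by $O(q^{(\ell-1)n})$.
\end{thm}
\begin{proof}
We use B\'ezout's theorem in the following form: a subvariety of a fixed affine space which is defined by equations of bounded degree has a bounded number of irreducible components. In particular, centralizers in $\hat G$ have a bounded number of components, and $|S_\varphi|$ is bounded for discrete $\varphi$.

\emph{Reduction to a torus.} If $\varphi$ is discrete, then the image of $W_F$ in the finite form of the $L$-group is finite, since a power of Frobenius maps into $S_\varphi$. By Jordan's theorem this image has an abelian subgroup $B\subset\hat G$ of bounded index. The intersection of $B$ with the identity component of its centralizer has bounded index in $B$ and lies in a torus. Now $F$ has only finitely many extensions of bounded degree. So there is a finite Galois extension $E/F$, depending only on $G$ and splitting all its maximal tori, such that every discrete $\varphi$ has a conjugate whose $\hat G$-component maps $W_E$ into $\hat S$. We consider only such conjugates. By class field theory, $\varphi|_{W_E}$ is then a character $\eta$ of $S(E)=X^\vee\otimes E^\times$.

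Let $\mf d$ be the different of $E/F$, with exponent $d$, and let $e$ be the ramification index. For large $n$ the Herbrand function satisfies $\psi_{E/F}(n)+1=e(n+1)-d$. So $\varphi$ has depth at most $n$ if and only if
\begin{equation}\label{eq:break}
\eta\text{ is trivial on }\exp(X^\vee\otimes\vp^{n+1}\mf d^{-1}).
\end{equation}

Let $Z\subset\hat G$ be the centralizer of $\varphi(W_E)$, and let $\Delta\subset W\rtimes\Gal(E/F)$ be the stabilizer of $\eta$. Each element of $\varphi(W_F)$ normalizes $Z$, and after multiplication by an element of $Z^\circ$ it normalizes $\hat S$ and represents an element of $\Delta$. Hence $\Delta$ maps onto $\Gal(E/F)$. A cocharacter of $\hat S$ which is fixed by $\Delta$ centralizes $Z$ and these representatives, and hence centralizes $\varphi$. Therefore $X^\Delta=0$. We call $\eta$, and also $\varphi$, \emph{regular} if $\Delta\cap W=1$.

\emph{Parameters which are not regular.} Fix $\Delta$ as above, with $\Delta\cap W\neq1$. By Galois descent, the $\Delta$-coinvariants of $X^\vee\otimes E$ have dimension at most $\ell-1$ over $F$. The quotient of $S(E)$ by a fixed small congruence subgroup has finite $\Delta$-coinvariants, because $X^\Delta=0$. So there are $O(q^{(\ell-1)n})$ $\Delta$-invariant characters $\eta$ which satisfy (\ref{eq:break}).

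For given $\eta$, an extension to $W_F$ is determined by its values on representatives of $\Gal(E/F)$. These extensions form a variety defined by equations of bounded degree. The $Z$-orbits on it are open, since $H^1(\Gal(E/F),\operatorname{Lie}Z)=0$. So their number is bounded. For each extension, the number of classes of homomorphisms from $\mathrm{SL}_2(\mathbb C)$ into its centralizer is also bounded. Thus the enhanced discrete parameters which are not regular contribute $O(q^{(\ell-1)n})$.

\emph{Regular parameters.} Here $Z=\hat S$. So $\varphi$ is trivial on $\mathrm{SL}_2(\mathbb C)$, normalizes $\hat S$, and defines a cocycle $\rho$ of $\Gamma$ with values in $W$. Two regular parameters are conjugate under $\hat G$ only if they are conjugate under $N_{\hat G}(\hat S)$. Let $T$ be the twist of $S$ by $\rho$, and let $W_\rho\subset W$ be the stabilizer of $\rho$. Then $S_\varphi=\hat T^\Gamma$, so $\varphi$ is discrete exactly when $T$ is anisotropic. As $G$ is quasi-split, each class in $H^1(F,W)$ is the type of a maximal torus of $G$ \cite{Rag}. So we may regard $T$ as an elliptic maximal torus.

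The cocycle $\rho$ lifts to a parameter with values in $N_{\hat G}(\hat S)\rtimes W_F$ \cite[Section 2.6]{LS}. The $\hat S$-classes of such lifts form a torsor under $H^1(W_F,\hat T)$, which is the character group of $T$. Restriction to $W_E$ corresponds to composition with the norm. Fix one lift, and take $n$ larger than its depth. By (\ref{eq:break}), the lifts of depth at most $n$ then correspond to the characters of $T/\exp(\Lambda_n)$, where
\[
\Lambda_n=\operatorname{Tr}_{E/F}\bigl(X_*(T)\otimes\vp^{n+1}\mf d^{-1}\bigr),\qquad
\Lambda_n^\perp=\vp^{-n}(\ft^*\cap\mc D)=\vp^{-n}\omega_T.
\]
Their number is $\vol(T)\vol(\omega_T)q^{\ell n}$. Since $H^1(\Gal(E/F),\hat T)$ is finite, the previous step shows that all but $O(q^{(\ell-1)n})$ of them are regular. The group $W_\rho$ acts freely on the regular ones. So the class of $\rho$ contributes
\begin{equation}\label{eq:galcount}
\frac{|\hat T^\Gamma/Z(\hat G)^\Gamma|}{|W_\rho|}\vol(T)\vol(\omega_T)\,q^{\ell n}+O(q^{(\ell-1)n})
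\end{equation}
enhanced parameters.

Finally, the $G$-classes of embeddings $T\to G$ which are stably conjugate to the inclusion are parametrized by the kernel of $H^1(F,T)\to H^1(F,G)$. By \cite[Theorem 1.2]{Kot} this map is dual to the inclusion of finite groups $Z(\hat G)^\Gamma\subset\hat T^\Gamma$. So there are $|\hat T^\Gamma/Z(\hat G)^\Gamma|$ such classes. The group $W_\rho$ acts on them. The orbits correspond to the tori $T_1\in\mc T$ of type $\rho$, and the stabilizers are the groups $W_{T_1}$. Hence the fraction in (\ref{eq:galcount}) equals $\sum_{T_1}|W_{T_1}|^{-1}$. The product $\vol(T_1)\vol(\omega_{T_1})$ depends only on the type. Summing over $\rho$ we obtain $v(\Omega^{\rm gal})$. The last assertion follows from Theorem \ref{thm:weyl}.
\end{proof}

\end{document}
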